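\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\ISOM}{\mathbf{Isom}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\IA}{\mathrm{IA}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Cp}{\mathbb{C}_p}
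\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\Kbar}{\overline{K}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\Fet}[1]{\mathsf{Sch}_{\textup{f\'et}/#1}}

\begin{document}

\title[Hyperbolic Curves over Infinite Galois Extensions]{Reconstruction of Hyperbolic Curves over Infinite Galois Extensions from Categories of Finite \'Etale Schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let \(k\) be a Galois extension, possibly infinite, of a finitely generated field of characteristic zero, and let \(X\) be a hyperbolic curve over \(k\). We prove that the category of finite \'etale \(X\)-schemes, viewed over \(k\), determines \(X\) and its isomorphisms whenever the outer Galois representation of \(X\) has infinite image. This hypothesis cannot be omitted, and it is automatic unless \(k\) contains \(\Qbar\). Thus the isomorphism form of Grothendieck's anabelian conjecture holds for all hyperbolic curves over every Galois extension \(k\neq\Qbar\) of a number field. Examples are the maximal solvable extension of \(\Q\), the field of totally real numbers, and certain pseudo-algebraically closed fields with free absolute Galois group.
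\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Let \(S\) be a scheme and \(\blacklozenge\) a set of properties of \(S\)-schemes. As in \cite{Yuji}, the \(S\)-schemes with all of these properties form a category \(\mathsf{Sch}_{\blacklozenge/S}\), and one may ask whether this category determines \(S\). It does for schemes of finite type over a locally Noetherian base \cite{Mzk04}, for all schemes over an arbitrary base \cite{vDdB}, and for reduced schemes over a locally Noetherian normal base \cite{Yuji}. Each of these categories contains the projective line over \(S\). The question behind them concerns the much smaller category
\[\Fet{S}\]
of finite \'etale \(S\)-schemes. Here the answer depends on the base field. For a smooth curve over an algebraically closed field of characteristic zero, this category depends only on the genus and the number of cusps.

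Grothendieck \cite{Gro} conjectured that a hyperbolic curve over a finitely generated field of characteristic zero is determined by this category, viewed over the base field. The conjecture was settled through work of Nakamura \cite{Nak}, Tamagawa \cite{Tam} and Mochizuki \cite{Mzk96,Mzk99}. A basic problem since then has been to find out how much arithmetic the base field must have. Mochizuki proved the conjecture over subfields of finitely generated extensions of \(\Q_p\) \cite{Mzk99}, or of the completed maximal unramified extension of \(\Q_p\) \cite{Mzk03}. Beyond these fields, the results in the literature known to us restrict either the varieties or the isomorphisms. Hoshi \cite{Hos} treats affine curves over Kummer-faithful fields, for isomorphisms assumed to preserve decomposition groups of points. Tsujimura \cite{Tsu} treats curves of genus zero over certain valued fields. Hoshi, Mochizuki and Tsujimura \cite{HMT} treat higher-dimensional configuration spaces of curves of genus zero over a class of fields that includes \(\Q^{\ab}\). These results rely on Kummer theory or on a suitable valuation of the base field. They do not apply, for example, to the maximal solvable extension of \(\Q\), whose multiplicative group is divisible.

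We show that, among Galois extensions of finitely generated fields, the only obstruction is the evident one, namely an essentially trivial Galois action.

For a hyperbolic curve \(X\) over a field \(k\), write \(\Delta_X\) for the geometric fundamental group and \(\rho_X:G_k\to\Out(\Delta_X)\) for the outer Galois representation. Given a second such curve \(Y\), there is a natural map
\begin{equation}\label{GC}
\Isom_k(X,Y)\to\Isom_{G_k}(\pi_1(X),\pi_1(Y))/\Inn(\Delta_Y).\tag{\(*\)}
\end{equation}
Write \(\ISOM_k(\Fet{Y},\Fet{X})\) for the groupoid of equivalences equipped with an isomorphism between the two resulting functors \(\Fet{\Spec k}\to\Fet{X}\). We prove:

\begin{thmA}
Let \(k\) be a Galois extension of a field finitely generated over \(\Q\), and let \(X,Y\) be hyperbolic curves over \(k\).
\begin{enumerate}
\item (Theorem \ref{thm:main})\\
If \(\rho_X(G_k)\) is infinite, then \eqref{GC} is bijective, and the functor
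\[\Isom_k(X,Y)\to\ISOM_k(\Fet{Y},\Fet{X}),\qquad f\mapsto f^*,\]
is an equivalence.
\item (Remark \ref{rem:sharp})\\
If \(\rho_X(G_k)\) is finite, then \eqref{GC} fails to be surjective for \(Y=X\) over some finite extension of \(k\).
\item (Corollary \ref{cor:fields})\\
If \(\Qbar\not\subset k\), then \eqref{GC} is bijective for all hyperbolic curves over \(k\), and indeed over any subfield of a finitely generated extension of \(k\).
\end{enumerate}
\end{thmA}

Assertion (3) covers every subfield of \(\Qbar\) whose Galois closure is not \(\Qbar\). One example is \(\Q^{\mathrm{tr}}(\sqrt{-1})\), where \(\Q^{\mathrm{tr}}\) is the field of totally real numbers. Every geometrically integral variety over this field has a rational point, and its absolute Galois group is free \cite[Example 5.10.7]{Jar}.

Let \(k/K\) be the given Galois extension. Since \(G_k\) is normal in \(G_K\), the centralizer \(Z\) of \(\rho_X(G_k)\) is normalized by \(G_K\), once \(X\) is defined over \(K\). The main task is to prove that \(Z\) is finite, for then Mochizuki's theorem over \(K\) applies. The argument is arranged as follows.
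\begin{itemize}
\item In Section \ref{sec:prop}, we give a homological criterion for an automorphism of a pro-\(p\) fundamental group to be inner.
\item In Section \ref{sec:geom}, we deduce that an infinite subgroup of \(\Out(\Delta_X)\) normalized by \(G_K\) has infinite image on the homology of some cover.
\item In Section \ref{sec:prym}, we study Prym varieties at a \(p\)-adic place. Those far up a suitable \(\Z_p\)-tower have good reduction. We also construct one whose Galois representation is not controlled by the Jacobian and abelian varieties with good reduction.
\item In Section \ref{sec:alex}, we show that two commuting groups normalized by \(G_K\) force each Prym variety to be controlled by the Jacobian and two other Prym varieties, which may be taken far up two \(\Z_p\)-towers.
\item In Section \ref{sec:cent}, we obtain a contradiction from the preceding two sections when \(Z\) is infinite, and we deduce Theorem A.
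\end{itemize}

Our results concern isomorphisms relative to \(k\). We do not treat open homomorphisms, or the recovery of \(k\) itself.

\subsection*{Notations and Conventions}

Base fields have characteristic zero. Throughout, \(K\) is a field finitely generated over \(\Q\), and \(p\) is a fixed odd prime.

A \emph{hyperbolic curve} \(X\) is the complement of \(r\) geometric points, its \emph{cusps}, in a smooth proper geometrically connected curve \(X^c\) of genus \(g\), where \(2g-2+r>0\). We write \(\Pi_X\) for the maximal pro-\(p\) quotient of \(\Delta_X\), \(H_X\) for \(\Pi_X^{\ab}\), and \(J_X\) for the Jacobian of \(X^c\). The groups \(\Delta_X\) and \(\Pi_X\) are topologically finitely generated and center-free. In particular, the target of \eqref{GC} is the set of \(G_k\)-equivariant outer isomorphisms \(\Delta_X\to\Delta_Y\). The module \(H_X\) is free over \(\Z_p\) and surjects onto \(T_pJ_X\). If the cusps are rational, the kernel is a sum of copies of \(\Z_p(1)\).

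A \emph{cover} of \(X\) is a connected finite \'etale cover of the geometric curve. We regard it as a hyperbolic curve over a finite extension of the base field. It is \emph{characteristic} if its subgroup of \(\Delta_X\) is characteristic. Characteristic covers are cofinal. If \(X'\) is a Galois cover, an Euler characteristic computation shows that each nontrivial irreducible representation \(W\) of the deck group occurs in \(H_{X'}\otimes\Qbar_p\) with multiplicity \((2g-2+r)\dim W\). In particular, the deck group acts faithfully on \(H_{X'}\).

We use the standard theory of semistable reduction, Raynaud uniformization and Berkovich curves, together with the following theorems.
\begin{itemize}
\item[(M)] For hyperbolic curves \(X,Y\) over \(K\), the set \(\Isom_K(X,Y)\) maps bijectively to the set of \(G_K\)-equivariant outer isomorphisms \(\Pi_X\to\Pi_Y\) \cite[Theorem A]{Mzk99}.
\item[(F)] For an abelian variety \(A\) over \(K\), the \(G_K\)-module \(V_pA\) is semisimple \cite[Chapter VI]{FW}. Hence the Lie algebra of the image of \(G_K\) is reductive.
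\item[(CI)] An abelian variety \(A\) over a finite extension of \(\Q_p\) has good reduction if and only if \(V_pA\) is crystalline. If \(A\) has semistable reduction, then \(V_pA\) is semistable \cite{CI}.
\item[(HM)] For a hyperbolic curve \(X\) over \(K\), the kernel of \(\rho_X\) acts trivially on \(\Qbar\). Indeed, it lies in the corresponding kernel for \(\mathbb{P}^1_K\setminus\{0,1,\infty\}\) \cite[Corollary 6.2]{HM}, to which \cite{Bel} applies.
\item[(FJ)] A nontrivial closed normal subgroup of the absolute Galois group of a number field is neither finite nor abelian \cite[Proposition 16.11.6]{FJ}.
\end{itemize}

\section{Automorphisms of Pro-\(p\) Groups}\label{sec:prop}

In this section, we put \(\Pi=\Pi_X\) for a hyperbolic curve \(X\), and we recognize inner automorphisms of \(\Pi\) from their action on the homology of covers. Every open subgroup of \(\Pi\) is again a group of this kind. The result is a pro-\(p\) counterpart of a theorem of Hadari on mapping classes \cite{Had}.

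We begin with subgroups of index \(p\). The comparison of coefficients in the proof is modelled on an argument of de Seguins Pazzis for pencils of diagonalizable matrices over a finite field.

\begin{lem}\label{lem:indexp}
Let \(z\in\Aut(\Pi)\) act trivially on \(\Pi^{\ab}\), and with finite order on the abelianization of every open subgroup of index \(p\). Then for each such subgroup \(\Pi_1\), some element of \(z\Inn(\Pi)\) acts trivially on \(\Pi_1^{\ab}\).
\end{lem}

\begin{proof}
Choose minimal generators \(\gamma_1,\dots,\gamma_n\) of \(\Pi\). They satisfy no relation if \(X\) is affine, and we take them to satisfy the single relation \(\prod_i[\gamma_{2i-1},\gamma_{2i}]=1\) if \(X\) is proper. For \(\xi,\eta\in\Hom(\Pi,\F_p)\cong\F_p^n\), put
\[(\xi\wedge\eta)(a,b)=\xi(a)\eta(b)-\xi(b)\eta(a).\]
Define \(\langle\xi,\eta\rangle\) to be \(0\) in the affine case and \(\sum_i(\xi\wedge\eta)(\gamma_{2i-1},\gamma_{2i})\) in the proper case. Write \(z(\gamma_j)\gamma_j^{-1}\) as a finite product \(\prod_i[a_{ij},b_{ij}]\), and define \(D_\xi\eta\in\Hom(\Pi,\F_p)\) by
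\[(D_\xi\eta)(\gamma_j)=\sum_i(\xi\wedge\eta)(a_{ij},b_{ij}).\]
Then \(D_\xi\eta\) is bilinear and alternating in \((\xi,\eta)\).

Let \(\zeta\) be a primitive \(p\)-th root of unity, \(O=\Z_p[\zeta]\), and \(\varpi=\zeta-1\). Fix \(\xi\neq0\) and put \(\chi=\zeta^\xi\). A cocycle \(c:\Pi\to O(\chi)\) satisfies
\[c([a,b])=(\chi(a)-1)c(b)-(\chi(b)-1)c(a).\]
Thus the module \(Z^1\subset O^n\) of cocycles is all of \(O^n\) in the affine case. In the proper case, it is the kernel of a linear form that reduces to the nonzero form \(\langle\xi,-\rangle\) modulo \(\varpi\). In both cases it is a direct summand with reduction \(\xi^\perp\). The same formula shows that \(z\) acts on \(Z^1\) as \(1+\varpi D\), where \(D\) reduces to \(D_\xi\).

The cocycle \((\chi-1)/\varpi\) is fixed by \(z\) and reduces to \(\xi\). The quotient \(L\) of \(Z^1\) by its span is therefore free, with \(L/\varpi L=\xi^\perp/\F_p\xi\). Moreover, \(L[1/p]=H^1(\Pi,O(\chi)[1/p])\) is the \(\chi\)-eigenspace of \(\Hom((\ker\xi)^{\ab},\Q_p(\zeta))\), so \(z\) has finite order on \(L\). Its eigenvalues are roots of unity congruent to \(1\) modulo \(\varpi\), hence powers of \(\zeta\). Thus \(\prod_{i=0}^{p-1}(z-\zeta^i)=0\) on \(L\). Dividing by \(\varpi^p\) and reducing, we obtain
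\begin{equation}\label{eq:Dp}
D_\xi^p\eta\equiv D_\xi\eta\pmod{\F_p\xi}\qquad\text{whenever \(\xi\neq0\) and \(\langle\xi,\eta\rangle=0\).}\tag{\(\dagger\)}
\end{equation}

Now let \(\xi,\eta\) be linearly independent with \(\langle\xi,\eta\rangle=0\), and put \(w=D_\xi\eta\). Note that \(D_{\xi+t\eta}\eta=w\) and \(D_\eta\xi=-w\). Applying \eqref{eq:Dp} to \((\xi+t\eta,\eta)\) and to \((\eta,\xi)\) gives, modulo the span of \(\xi\) and \(\eta\),
\[(D_\xi+tD_\eta)^{p-1}w\equiv w\quad(t\in\F_p),\qquad D_\eta^{p-1}w\equiv w.\]
The first congruence has degree less than \(p\) in \(t\), so it holds coefficientwise. Its coefficient of \(t^{p-1}\) gives \(D_\eta^{p-1}w\equiv0\). Hence \(w\equiv0\).

Every nonzero vector of \(\xi^\perp/\F_p\xi\) is thus an eigenvector of \(D_\xi\), so \(D_\xi\) acts there as a scalar \(e\in\F_p\). Since \((\zeta^i-1)/\varpi\equiv i\) modulo \(\varpi\), it follows that \(z\) acts on \(L\) as \(\zeta^e\). Conjugation by \(\gamma\in\Pi\) acts on \(L\) as \(\chi(\gamma)\). So some element of \(z\Inn(\Pi)\) is trivial on the \(\chi\)-eigenspace. By Galois conjugation it is trivial on the eigenspaces of all nontrivial characters of \(\Pi/\ker\xi\), and by hypothesis it is trivial on the remaining eigenspace.
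\end{proof}

Iterating the lemma gives the desired criterion.

\begin{prop}\label{prop:inner}
Let \(z\in\Aut(\Pi)\) act trivially on \(\Pi^{\ab}\), and with finite order on the abelianization of every characteristic open subgroup. Then \(z\) is inner.
\end{prop}

\begin{proof}
Suppose that an element of \(z\Inn(\Pi)\) stabilizes an open subgroup \(U\). Then it has finite order on \(U^{\ab}\). Indeed, if \(U'\subset U\) is open and characteristic in \(\Pi\), then \(z\) and \(\Inn(\Pi)\) generate a finite group of automorphisms of \((U')^{\ab}\), and \((U')^{\ab}\to U^{\ab}\) has finite cokernel.

Choose open normal subgroups \(\Pi=\Pi_0\supset\Pi_1\supset\cdots\) of \(\Pi\), each of index \(p\) in the preceding one, with trivial intersection. By induction and Lemma \ref{lem:indexp}, there are elements \(z_i\in z\Inn(\Pi)\) that stabilize \(\Pi_i\) and act trivially on \(\Pi_i^{\ab}\). As \(\Pi/\Pi_i\) acts faithfully on \(\Pi_i^{\ab}\), the element \(z_i\) is trivial on \(\Pi/\Pi_i\). Hence \(z_i\to1\). Since \(z\Inn(\Pi)\) is compact, it contains \(1\).
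\end{proof}

\section{Geometric Automorphisms}\label{sec:geom}

In this section, \(X\) is a hyperbolic curve over \(K\). We call an element of \(\Out(\Delta_X)\) \emph{geometric} if it comes from the finite group \(\Aut(X_{\Kbar})\), and we give a homological test for a subgroup to consist of geometric elements. For \(Z\subset\Out(\Delta_X)\), we write \(\widetilde Z\) for its inverse image in \(\Aut(\Delta_X)\).

First, we treat a single automorphism.

\begin{lem}\label{lem:descent}
Let \(\alpha\in\Aut(\Delta_X)\). Suppose that, for each characteristic cover \(X'\) of genus at least \(2\), the action of \(\alpha\) on \(H_{X'}\) descends to \(T_pJ_{X'}\) and agrees there with the action of an automorphism of \((X')^c\). Then the class of \(\alpha\) is geometric.
\end{lem}

\begin{proof}
Let \(X'\) be such a cover that is ramified over every cusp, \(\Gamma\) its deck group, and \(\varphi\) the given automorphism. The automorphism group of \((X')^c\) acts faithfully on \(T_pJ_{X'}\). Hence \(\varphi\) normalizes \(\Gamma\) and acts on it as \(\alpha\) does. So \(\varphi\) descends to an automorphism \(f\) of \(X^c_{\Kbar}\) preserving the branch locus, that is, to an element of \(\Aut(X_{\Kbar})\). The outer actions of \(f\) and \(\alpha\) on \(\Gamma\) agree. As \(\Aut(X_{\Kbar})\) is finite, one \(f\) serves for a cofinal family of covers, and this \(f\) induces the class of \(\alpha\).
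\end{proof}

Next, we combine Proposition \ref{prop:inner} with Mochizuki's theorem.

\begin{prop}\label{prop:geom}
Let \(Z\subset\Out(\Delta_X)\) be a closed subgroup normalized by \(\rho_X(G_K)\). Every element of \(Z\) is geometric if one of the following conditions holds:
\begin{enumerate}
\item \(\widetilde Z\) acts on \(H_{X'}\) through a finite group for every characteristic cover \(X'\).
\item \(Z\subset\rho_X(G_K)\), and \(\widetilde Z\) acts on \(T_pJ_{X'}\) through a finite group for every characteristic cover \(X'\).
\end{enumerate}
\end{prop}

\begin{proof}
Let \(X'\) be a characteristic cover of genus at least \(2\), defined over a finite extension \(K'\) of \(K\). Put \(Y=X'\) in case (1) and \(Y=(X')^c\) in case (2). Then \(\widetilde Z\) acts on \(\Pi_Y\); in case (2) this holds because the elements of \(\widetilde Z\) come from \(\pi_1(X)\) and so preserve cuspidal inertia.

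Let \(U\subset\Pi_Y\) be open and characteristic. For a sufficiently large characteristic cover \(X''\), the \(\widetilde Z\)-module \(U^{\ab}\otimes\Q_p\) is a quotient of \(H_{X''}\otimes\Q_p\) in case (1), and of \(V_pJ_{X''}\) in case (2). Thus \(\widetilde Z\) acts on \(U^{\ab}\) through a finite group. By Proposition \ref{prop:inner}, the image of \(\widetilde Z\) in \(\Out(\Pi_Y)\) is finite. This image is normalized by \(G_{K'}\), hence centralized by an open subgroup of \(G_{K'}\). By (M), it comes from \(\Aut(Y_{\Kbar})\). Now apply Lemma \ref{lem:descent}.
\end{proof}

\section{Prym Varieties}\label{sec:prym}

In this section, \(X\) is a hyperbolic curve over \(K\), and we study the reduction of the Prym varieties of its cyclic covers of \(p\)-power degree. A \emph{character} always means a continuous homomorphism \(H_X\to\Qbar_p^\times\) of finite order.

\begin{defi}\
\begin{enumerate}
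\item A \emph{place} is an embedding \(\iota:\Kbar\to\Qbar_p\). It sends each finite extension \(L\) of \(K\) into a finite extension \(E\) of \(\Q_p\), and so gives a homomorphism \(G_E\to G_L\). Local notions ``at \(\iota\)'' refer to a sufficiently large \(E\). An abelian variety is \emph{good at \(\iota\)} if it has potentially good reduction there. A \(p\)-adic representation of \(G_L\) is \emph{good at \(\iota\)} if it is potentially crystalline there.
\item We write \(t_\iota(X)\) for the first Betti number of the Berkovich space \((X^c_{\Cp})^{\an}\) at \(\iota\). It equals the toric rank of the semistable reduction of \(J_X\), so it does not decrease in covers.
\item A class \(\lambda\in\Hom(H_X,\Q_p)\) is \emph{ramified at \(\iota\)} if its orbit under the inertia group of \(G_E\) is infinite. The other classes form a subspace \(U_\iota\). For \(\sigma\in G_K\), we have \(U_{\iota\sigma}=\sigma^{-1}U_\iota\).
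\item For a character \(\chi\), we write \(X_\chi\) for the associated cyclic cover. For \(\chi\neq1\), the \emph{Prym variety} \(A_\chi\) is the quotient of \(J_{X_\chi}\) by the image of \(J_{X_{\chi^p}}\). It is good at \(\iota\) if and only if \(t_\iota(X_\chi)=t_\iota(X_{\chi^p})\).
\end{enumerate}
\end{defi}

First, we find ramified classes.

\begin{lem}\label{lem:place}
Every nonzero \(G_K\)-stable subspace \(S\subset\Hom(H_X,\Q_p)\) contains a class that is ramified at some place.
\end{lem}

\begin{proof}
Spread \(X\) out to a family of hyperbolic curves over a smooth integral \(\Q\)-variety \(B\) with function field \(K\). Then \(\det S\) defines a homomorphism \(\delta:\pi_1(B)\to\Z_p^\times\). Its restriction to a closed point of \(B\) has infinite order, since the Frobenius weights on \(H^1\) of a smooth curve are positive. By class field theory, this restriction has infinite order on the inertia group of some prime above \(p\).

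We thus have a finite extension \(E/\Q_p\) and a point \(b\in B(E)\) at which \(\delta\) does not send the inertia group into \(\mu_{p-1}\). This condition is visible modulo a power of \(p\). By Krasner's lemma, it holds on a neighborhood of \(b\) in \(B(E)\). As \(B\) is smooth, Baire's theorem gives a point of this neighborhood lying over the generic point of \(B\). Extend the resulting embedding \(K\to E\) to a place. The inertia group there has infinite image in \(\GL(S)\).
\end{proof}

The next lemma is well known (cf.\ \cite{Mzk96}), and we recall the argument.

\begin{lem}\label{lem:loops}
For every place \(\iota\), some cover \(X'\) satisfies \(t_\iota(X')\geq2\).
\end{lem}

\begin{proof}
We may assume that \(X\) is proper of genus \(g\geq2\). Consider its cover with deck group \(\Gamma=(\Z/p)^{2g}\). If this cover had good reduction, then \(\Gamma\) would act faithfully on the special fiber, with smooth quotient of genus \(g\). The action would be free by the Hurwitz formula. This is impossible, since the quotient has \(p\)-rank at most \(g\).

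We may therefore assume that the stable reduction of \(X\) is singular. Put \(t=t_\iota(X)\), and let \(s\) be the number of components whose normalization has positive genus. If \(t=0\), then \(s\geq2\). If \(t=1\), then \(s\geq1\). Take an odd prime \(\ell\neq p\) and an \'etale \(\Z/\ell\)-cover of the special fiber that is nontrivial on each of these \(s\) normalizations. It lifts to a cover \(X'\), and counting nodes and components gives
\[t_\iota(X')-1=\ell(t-1)+s(\ell-1)\geq1.\qedhere\]
\end{proof}

Next, we show that Prym varieties become good in the tower of a ramified class. The estimate for logarithmic differentials and the gluing argument below follow Lepage \cite[\S4]{Lep}.

\begin{lem}\label{lem:good}
Let \(\lambda\in\Hom(H_X,\Z_p)\) be ramified at \(\iota\). There is an integer \(n_0\) with the following property. Let \(\zeta\) be a root of unity of order \(p^n\) with \(n\geq n_0\), and let \(\chi\) be a character such that \(\zeta^\lambda\) is a power of \(\chi\). Then \(\chi\neq1\), and \(A_\chi\) is good at \(\iota\).
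\end{lem}

\begin{proof}
Fix an isomorphism \(\Z_p\cong\Z_p(1)\) over \(\Cp\), and let \(X_n\) be the \(\Z/p^n\)-torsor over \(X_{\Cp}\) defined by \(\lambda\). Say that a Berkovich point \emph{splits} in a torsor if its decomposition group is trivial. The torsor is then trivial near that point.

\emph{Step 1: a differential form.} Let \(j:X\to\mathbf J\) be an Albanese morphism to the generalized Jacobian, so that \(H_X=T_p\mathbf J\). Take \(E\) so large that \(j\) is defined over \(E\) and the N\'eron lft-model of \(\mathbf J\) \cite[Chapter 10]{BLR} has semi-abelian identity component. Its formal group \(\cF\) is \(p\)-divisible and commutes with further finite extensions of \(E\). The generic fiber \(\cF_{\Cp}\) is an open subgroup of \(\mathbf J_{\Cp}^{\an}\).

Both \(V_p\mathbf J\) and \(V_p\cF\) are Hodge--Tate with weights in \(\{0,1\}\), and the weight \(1\) has multiplicity \(\dim\mathbf J\) in each. So their quotient has only the weight \(0\), and inertia acts on it through a finite group \cite{Sen}. Hence \(\lambda\) is nonzero on \(T_p\cF\). By Cartier duality \cite{Tate}, \(\lambda|_{T_p\cF}\) comes from a nonzero homomorphism \(e:\cF\to\widehat{\mathbb G}_m\) over \(\mathcal O_{\Cp}\). The form \(de/e\) extends to a nonzero invariant differential on \(\mathbf J_{\Cp}\). Let \(\theta\neq0\) be its pull-back to \(X_{\Cp}\).

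The torsor \(X_n\) is the pull-back of a translation-invariant torsor over \(\mathbf J_{\Cp}\), whose restriction to \(\cF_{\Cp}\) is the Kummer torsor of \(e\). Consider a semistable model of \(X^c\) and a smooth closed point of its special fiber to which no cusp specializes. Let \(D=\{|t|<1\}\) be the residue disc of this point. By the N\'eron mapping property, \(j(D)\) lies in a coset of \(\cF_{\Cp}\). Thus \(X_n|_D\) is the Kummer torsor of a unit \(u\) on \(D\) with \(du/u=\theta\). If this torsor is trivial, then \(u=w^{p^n}\) for a unit \(w\) on \(D\), and
\begin{equation}\label{eq:disc}
|\theta/dt|=|p|^n\,|w'/w|\leq|p|^n\quad\text{on }D.\tag{\(\ddagger\)}
\end{equation}

\emph{Step 2: the skeleton.} Fix a semistable model of \(X^c\) in which the cusps specialize to distinct smooth points, and let \(\Sigma\) be its skeleton. The complement of the finite graph \(\Sigma\) is a disjoint union of open discs, each containing at most one cusp. The dualizing sheaf of the model gives a metric on differentials. The function \(\|\theta\|\) is continuous and positive on \(\Sigma\), so we may choose \(n_0\) with \(\|\theta\|>|p|^{n_0}\) on \(\Sigma\).

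Let \(y\in\Sigma\) be of type 2. After extending \(E\) and blowing up nodes, which does not change the metric, \(y\) corresponds to a component of a semistable model. On all but finitely many residue discs of this component, \(|\theta/dt|=\|\theta\|(y)\). If \(y\) splits in \(X_n\), then \(X_n\) is trivial on all but finitely many of these discs. For \(n\geq n_0\), this contradicts \eqref{eq:disc}. So no point of type 2 of \(\Sigma\) splits in \(X_n\), and therefore none splits in \(X_\chi\). In particular, \(\chi\neq1\).

\emph{Step 3: the loops.} Put \(Y=(X^c_{\chi,\Cp})^{\an}\), and let \(\tau\) be a deck transformation of order \(p\). Let \(x\in Y\) be a point of type 2 that is not fixed by \(\tau\). The deck group is a cyclic \(p\)-group, so the image \(y\) of \(x\) splits. By Step 2, \(y\) lies in one of the discs complementary to \(\Sigma\). In a suitable coordinate \(t\) on that disc, \(y\) is the boundary point of \(\{|t|\leq a\}\), and the cover is trivial over some annulus \(\{a<|t|<a'\}\).

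Glue the cover over \(\{|t|<a'\}\) to the trivial cover of \(\{|t|>a\}\subset\mathbb P^1\). We obtain a finite cover of \(\mathbb P^1_{\Cp}\) branched over at most one point, which is trivial by GAGA. Hence \(x\) lies in an open disc of \(Y\), and so on no embedded circle.

Points of type 2 are dense in every embedded circle of \(Y\). Thus \(\tau\) fixes these circles pointwise and acts trivially on the topological homology \(H_1(Y,\Q)\). Passing to the quotient by \(\tau\) gives \(t_\iota(X_\chi)=t_\iota(X_{\chi^p})\).
\end{proof}

We use this to find a Prym variety that distinguishes two conjugate places.

\begin{lem}\label{lem:moved}
Suppose that \(t_\iota(X)\geq2\). Then there are \(\sigma\in G_K\) and a character \(\chi_0\neq1\) such that \(A_{\chi_0}\) is good at \(\iota\sigma\) but not at \(\iota\).
\end{lem}

\begin{proof}
Put \(W=\Hom(T_pJ_X,\Q_p)\), and let \(T\subset W\) be the first topological cohomology of the Berkovich space at \(\iota\). Suppose that \(T\subset U_{\iota\sigma}\) for all \(\sigma\in G_K\). Then the \(G_K\)-span \(S\) of \(T\) lies in \(U_\iota\), so \(S\) is good at \(\iota\). By Raynaud uniformization, \(W/T\) is dual to the rational Tate module of a \(p\)-divisible group over \(\mathcal O_E\). Hence its quotient \(W/S\) is good at \(\iota\). By (F), \(W\cong S\oplus W/S\) is good at \(\iota\). This contradicts (CI), because \(t_\iota(X)>0\).

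So some \(\lambda\in T\) is ramified at some \(\iota\sigma\). Scale it so that \(\lambda(H_X)=\Z_p\), and put \(\chi_0=\zeta^\lambda\) with \(\zeta\) of large order \(p^n\). By Lemma \ref{lem:good}, \(A_{\chi_0}\) is good at \(\iota\sigma\). At \(\iota\), the cover \(X_{\chi_0}\) is topological, so \(A_{\chi_0}\) has toric rank \((p^n-p^{n-1})(t_\iota(X)-1)>0\).
\end{proof}

Good reduction can be tested on simple factors of the monodromy.

\begin{lem}\label{lem:ideals}
Let \(A\) be an abelian variety over \(K\), \(B\) an isogeny factor of \(A\), and \(\fg\) the Lie algebra of the image of \(G_K\) in \(\GL(V_pA)\). Regard each simple ideal of \(\fg\) as a representation of an open subgroup of \(G_K\). Then \(B\) is good at \(\iota\) if and only if every simple ideal acting nontrivially on \(V_pB\) is good at \(\iota\).
\end{lem}

\begin{proof}
Such an ideal embeds in \(\End(V_pB)\), which gives necessity.

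For sufficiency, enlarge \(K\) so that the Zariski closure \(\mathbf G\) of the image of \(G_K\) in \(\GL(V_pB)\) is connected. It is reductive by (F), and its adjoint representation is the sum of these ideals and a trivial representation. Take \(E\) so large that \(V_pB\) is semistable and the adjoint representation is crystalline. Then \(D_{\mathrm{st}}\) is a fiber functor on the representations of \(\mathbf G\), and the monodromy operator is a tensor derivation of it. After extension of scalars, this operator is therefore an element of \(\operatorname{Lie}(\mathbf G)\otimes\Qbar_p\). It is nilpotent on \(V_pB\) and central, hence zero. Thus \(V_pB\) is crystalline, and (CI) applies.
\end{proof}

Finally, we put these facts into the form needed in Section \ref{sec:cent}.

\begin{prop}\label{prop:new}
Suppose that \(t_\iota(X)\geq2\). There is a character \(\chi_0\neq1\) with the following property. Let \(B\) be an abelian variety over \(\Kbar\) that is good at \(\iota\), and let \(L/K\) be a finite extension over which \(B\) and \(A_{\chi_0}\) are defined. Let \(M\) be the kernel of the action of \(G_L\) on \(H_X\oplus T_pB\). Then the image of \(M\) in \(\GL(V_pA_{\chi_0})\) is not virtually solvable.
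\end{prop}

\begin{proof}
Enlarge \(K\) so that \(G_K\) stabilizes each simple ideal of the Lie algebra attached to \(J_X\). Then take \(\sigma\in G_K\) and \(\chi_0\) as in Lemma \ref{lem:moved}. Let \(\fg\) be the Lie algebra attached to \(A_{\chi_0}\times J_X\times B\). By Lemma \ref{lem:ideals}, some simple ideal \(\fs\subset\fg\) acts nontrivially on \(V_pA_{\chi_0}\) and is good at \(\iota\sigma\) but not at \(\iota\).

By the same lemma, \(\fs\) acts trivially on \(V_pB\). It also acts trivially on \(V_pJ_X\). Otherwise it would be isomorphic to a simple ideal of the Lie algebra attached to \(J_X\). That ideal is a representation of all of \(G_K\), so it is good at \(\iota\) if and only if it is good at \(\iota\sigma\).

Let \(M'\) be the kernel of the action of \(G_L\) on \(V_p(J_X\times B)\). We have shown that the Lie algebra of its image in \(\GL(V_pA_{\chi_0})\) contains a copy of \(\fs\). Since \(J_X\neq0\), the \(p\)-adic cyclotomic character is trivial on \(M'\). So \(M'\) acts on \(H_X\) through a virtually abelian group, that is, \(M'/M\) is virtually abelian. Hence the Lie algebra of the image of \(M\) is not solvable.
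\end{proof}

\section{The Alexander Module}\label{sec:alex}

In this section, we study commuting groups of automorphisms of \(\Pi=\Pi_X\). We use the module that interpolates the homology of all cyclic \(p\)-covers, as in Ihara's work on Galois representations \cite{Iha}. The arguments are purely algebraic.

Put \(H=H_X\) and \(\Lambda=\Z_p[[H]]\), and let \(\cK\) be the fraction field of the regular local ring \(\Lambda\). The \emph{Alexander module} \(P\) is the abelianization of the closed commutator subgroup of \(\Pi\). It is finitely generated over \(\Lambda\). For a character \(\chi\), put
\[V=P\otimes_\Lambda\cK,\qquad V_\chi=P\otimes_{\Lambda,\chi}\Qbar_p.\]
The group \(\Aut(\Pi)\) acts semilinearly on \(V\). The kernel \(\IA\) of its action on \(H\) acts linearly on \(V\) and on each \(V_\chi\). An inner automorphism acts on \(V\) as a scalar in \(H\subset\Lambda^\times\).

First, we compare \(V\) with its specializations.

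\begin{lem}\label{lem:special}
Let \(\chi\neq1\) be a character.
\begin{enumerate}
\item \(V_\chi\) is \(\IA\)-equivariantly isomorphic to the \(\chi\)-eigenspace of \(H_{X_\chi}\otimes\Qbar_p\).
\item The characteristic polynomial of \(u\in\IA\) on \(V\) has coefficients in \(\Lambda\), and \(\chi\) sends it to the characteristic polynomial of \(u\) on \(V_\chi\).
\end{enumerate}
\end{lem}

\begin{proof}
With \(H'=\ker\chi\subset H\), there is an exact sequence
\[H_2(H',\Z_p)\to P_{H'}\to H_{X_\chi}\to H'\to0.\]
The group \(H\) acts trivially on \(H_2(H',\Z_p)\) and on \(H'\), which gives (1).

In particular, \(\dim V_\chi=2g-2+r\) for all \(\chi\neq1\). The nontrivial characters are Zariski dense in \(\Spec\Lambda\), so this number is \(\dim V\). Hence \(P\) is free at the prime defined by each \(\chi\neq1\). The eigenvalues of \(u\) on \(V\) are integral over the normal ring \(\Lambda\), and (2) follows.
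\end{proof}

For a closed subgroup \(Z\subset\Aut(\Pi)\), let \(H[Z]\) be the set of elements of \(H\) with finite \(Z\)-orbit. It is a saturated submodule, and it is unchanged when \(Z\) is replaced by an open subgroup. It equals \(H\) exactly when \(Z\) acts on \(H\) through a finite group.

\begin{lem}\label{lem:measure}
Let \(\mu\in\Lambda\) be fixed by \(Z\). If two characters \(\chi,\chi'\) agree on \(H[Z]\), then \(\chi(\mu)=\chi'(\mu)\).
\end{lem}

\begin{proof}
We may assume that \(Z\) acts on \(H\) through a pro-\(p\) group. View \(\mu\) as a \(\Z_p\)-valued measure on \(H\). The locally constant function \(\chi-\chi'\) vanishes on \(H[Z]\). So it suffices to show that \(\mu(U)=0\) for each coset \(U\) of a subgroup \(p^mH\) that is disjoint from \(H[Z]\).

The stabilizer \(Z_U\) of \(U\) is open in \(Z\), so all of its orbits in \(U\) are infinite. Fix \(s\geq1\). By compactness, for large \(m'\) all orbits of \(Z_U\) in \(U/p^{m'}H\) have at least \(p^s\) elements. Their cardinalities are powers of \(p\), and \(\mu\) gives the same mass to all members of an orbit. Hence \(p^s\) divides \(\mu(U)\), for every \(s\).
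\end{proof}

The next proposition is the central step of the paper.

\begin{prop}\label{prop:commuting}
Let \(G,Z_1,Z_2\subset\Aut(\Pi)\) be closed subgroups such that \(G\) normalizes \(Z_1\) and \(Z_2\), and \([Z_1,Z_2]\subset\Inn(\Pi)\). Let \(\chi_0,\chi_1,\chi_2\) be nontrivial characters such that \(\chi_i\) agrees with \(\chi_0\) on \(H[Z_i]\) for \(i=1,2\). If a subgroup \(M\subset G\cap\IA\) acts unipotently on \(V_{\chi_1}\) and \(V_{\chi_2}\), then its image in \(\GL(V_{\chi_0})\) is virtually solvable.
\end{prop}

\begin{proof}
We may assume that \(Z_1\) and \(Z_2\) contain \(\Inn(\Pi)\). Then they normalize each other. Put \(d=\dim V>0\). The groups \(Z_1\cap\IA\) and \(Z_2\cap\IA\) commute on \(V\). Indeed, a commutator between them acts as a scalar \(h\in H\). Taking determinants gives \(h^d=1\), so \(h=1\).

Let \(\mathcal A\subset\End_\cK(V)\) be the algebra spanned by \(Z_1\cap\IA\), and let \(R\) be its radical. The semisimple algebra \(A=\mathcal A/R\) acts faithfully on \(V'=\bigoplus_iR^iV/R^{i+1}V\). Let \(C\) be its commutant in \(\End_\cK(V')\). The groups \(G,Z_1,Z_2\) normalize \(\mathcal A\). They therefore act semilinearly on \(V'\), and by conjugation on \(A\) and \(C\). By construction,
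\[Z_2\cap\IA\text{ acts trivially on }A,\qquad Z_1\cap\IA\text{ acts trivially on }C.\]

For \(u\in G\cap\IA\), let \(a(u)\) and \(c(u)\) be the traces of \(u\) on \(A\) and on \(C\). Let \(\overline\Lambda\) be the integral closure of \(\Lambda\) in an algebraic closure \(\overline{\cK}\). The eigenvalues of \(u\) on \(V\) are units of \(\overline\Lambda\), and its eigenvalues on \(A\) and \(C\) are ratios of these. Hence \(a(u),c(u)\in\Lambda\).

For \(z\in Z_2\), the commutator \(zuz^{-1}u^{-1}\) lies in \(Z_2\cap\IA\), so
\[z(a(u))=a(zuz^{-1})=a(u),\]
where the middle term again denotes a trace on \(A\). In the same way, \(c(u)\) is fixed by \(Z_1\). Lemma \ref{lem:measure} now gives
\[\chi_0(a(u))=\chi_2(a(u)),\qquad\chi_0(c(u))=\chi_1(c(u)).\]

Extend each \(\chi_i\) to a ring homomorphism \(\overline\Lambda\to\Qbar_p\), and let \(m\in M\). By Lemma \ref{lem:special}, both \(\chi_1\) and \(\chi_2\) send all eigenvalues of \(m\) on \(V\) to \(1\). Hence \(\chi_0(a(m^j))=\dim A\) and \(\chi_0(c(m^j))=\dim C\) for all \(j\geq1\). By Newton's identities, \(\chi_0\) sends all eigenvalues of \(m\) on \(A\) and \(C\) to \(1\).

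Decompose \(V'\otimes\overline{\cK}=\bigoplus_iV_i\), with \(V_i=W_i\otimes W_i'\), so that
\[A\otimes\overline{\cK}=\prod_i\End(W_i),\qquad C\otimes\overline{\cK}=\prod_i\End(W_i').\]
The element \(m\) permutes the primitive central idempotents. A nontrivial permutation would have a root of unity other than \(1\) as an eigenvalue, and \(\chi_0\) cannot send such a number to \(1\). So \(M\) preserves each \(V_i\). Since \(\End(V_i)=\End(W_i)\otimes\End(W_i')\), all eigenvalues of \(m\) on \(V_i\) have the same image under \(\chi_0\).

If \(m\) is a product of commutators in \(M\), then \(\det(m|V_i)=1\), so this common image is a root of unity of order at most \(d\). By Lemma \ref{lem:special}, \((m^{d!}-1)^d=0\) on \(V_{\chi_0}\). Let \(\mathbf M\) be the Zariski closure of the image of \(M\) in \(\GL(V_{\chi_0})\). The last identity persists on the derived group of \(\mathbf M\), whose identity component is therefore unipotent. Hence the identity component of \(\mathbf M\) is solvable.
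\end{proof}

\section{The Centralizer}\label{sec:cent}

In this section, we compute the centralizer of a normal subgroup of \(G_K\) in \(\Out(\Delta_X)\) and derive Theorem A. We first show that the cyclotomic character may be discarded.

\begin{lem}\label{lem:infinite}
Let \(X\) be a hyperbolic curve over \(K\), \(N\subset G_K\) a closed normal subgroup, and \(N_1\subset N\) the kernel of the \(p\)-adic cyclotomic character. If \(N\) acts nontrivially on \(\Qbar\), or if \(\rho_X(N)\) is infinite, then \(\rho_X(N_1)\) is infinite.
\end{lem}

\begin{proof}
If \(N\) acts trivially on \(\Qbar\), then \(N_1=N\). Otherwise, the image of \(N\) in the absolute Galois group of the number field \(K\cap\Qbar\) is a nontrivial closed normal subgroup. By (FJ), it is not abelian. So the image of \(N_1\) is nontrivial, and by (FJ) it is infinite. Now apply (HM).
\end{proof}

\begin{thm}\label{thm:cent}
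Let \(X\) be a hyperbolic curve over \(K\), and let \(N\subset G_K\) be a closed normal subgroup with \(\rho_X(N)\) infinite. Then every element of the centralizer \(Z\) of \(\rho_X(N)\) in \(\Out(\Delta_X)\) is geometric.
\end{thm}

\begin{proof}
By Lemma \ref{lem:infinite}, we may assume that the \(p\)-adic cyclotomic character is trivial on \(N\). Let \(\widetilde N\subset\Aut(\Delta_X)\) be the inverse image of \(\rho_X(N)\). The closed subgroups \(\widetilde N\) and \(\widetilde Z\) are normalized by \(\pi_1(X)\), and they commute modulo \(\Inn(\Delta_X)\). Suppose that \(Z\) has an element that is not geometric.

\emph{Step 1: a cover and a place.} By Proposition \ref{prop:geom}, there is a characteristic cover \(X'\) such that \(\widetilde Z\) has infinite image on \(H_{X'}\) and \(\widetilde N\) has infinite image on \(T_pJ_{X'}\). Both properties pass to larger characteristic covers.

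The annihilator of \(H_{X'}[\widetilde Z]\) in \(\Hom(H_{X'},\Q_p)\) is nonzero and Galois-stable. By Lemma \ref{lem:place}, it contains an integral class \(\lambda_2\) that is ramified at some place \(\iota\). The pull-back of \(\lambda_2\) to a larger characteristic cover is still ramified at \(\iota\), and it still kills the elements with finite \(\widetilde Z\)-orbit. By Lemma \ref{lem:loops}, we may therefore assume that \(t_\iota(X')\geq2\).

\emph{Step 2: a second ramified class.} We claim that some integral class \(\lambda_1\) kills \(H_{X'}[\widetilde N]\) and is ramified at the same place \(\iota\). Put \(W=V_pJ_{X'}\), and let \(W_0\neq W\) be the Galois-stable subspace of vectors with finite \(\widetilde N\)-orbit. Its annihilator \(S\subset W^\vee\) kills \(H_{X'}[\widetilde N]\). So it suffices to show that \(S\not\subset U_\iota\).

Suppose that \(S\subset U_\iota\). The cup product takes values in \(\Q_p(-1)\), on which inertia has infinite image. Hence \(S\) is isotropic, which means that \(W_0^\perp\subset W_0\) for the Weil pairing. As \(\widetilde N\) preserves this pairing, it acts through a finite group on \(W/W_0\), which is dual to \(W_0^\perp\). By (F), \(W\cong W_0\oplus W/W_0\) under an open subgroup of \(\widetilde N\). Thus \(\widetilde N\) has finite image on \(W\), contrary to Step 1. The claim follows.

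\emph{Step 3: three Prym varieties.} From now on, characters and Prym varieties refer to \(X'\). Take \(\chi_0\) as in Proposition \ref{prop:new}, and put
\[\chi_i=\chi_0\,\zeta^{\lambda_i}\qquad(i=1,2),\]
where \(\zeta\) is a root of unity of large \(p\)-power order. If \(q\) is the order of \(\chi_0\), then \(\chi_i^q=(\zeta^q)^{\lambda_i}\). By Lemma \ref{lem:good}, both \(\chi_i\) are nontrivial, and \(B=A_{\chi_1}\times A_{\chi_2}\) is good at \(\iota\).

Choose a finite extension \(L/K\) over which \(X'\) has a rational point. This point gives a homomorphism \(G_L\to\pi_1(X)\), and hence an action of \(G_L\) on \(\Pi_{X'}\). Enlarge \(L\) so that \(G_L\) fixes \(\chi_0,\chi_1,\chi_2\). The three cyclic covers then acquire models over \(L\), and we enlarge \(L\) again so that their cusps are rational. By Lemma \ref{lem:special}, each \(V_{\chi_i}\) is an extension of the \(\chi_i\)-eigenspace of \(V_pA_{\chi_i}\otimes\Qbar_p\) by a sum of copies of \(\Qbar_p(1)\).

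Let \(M\) be the kernel of the action of \(G_L\) on \(H_{X'}\oplus T_pB\). The \(p\)-adic cyclotomic character is trivial on \(M\). So \(M\) maps into \(\IA\) and acts unipotently on \(V_{\chi_1}\) and \(V_{\chi_2}\).

\emph{Step 4: the contradiction.} Choose an open normal subgroup \(\Omega\) of the profinite group \(\Aut(\Delta_X)\) such that each inner automorphism in \(\Omega\) comes from \(\Delta_{X'}\). Let \(G,Z_1,Z_2\) be the images in \(\Aut(\Pi_{X'})\) of \(\pi_1(X)\), \(\widetilde N\cap\Omega\) and \(\widetilde Z\cap\Omega\), respectively. Then \(G\) normalizes \(Z_1\) and \(Z_2\), and \([Z_1,Z_2]\subset\Inn(\Pi_{X'})\). By the choice of \(\lambda_i\), the characters \(\chi_i\) and \(\chi_0\) agree on \(H_{X'}[Z_i]\).

By Proposition \ref{prop:commuting}, \(M\) has virtually solvable image on \(V_{\chi_0}\), and hence on the \(\chi_0\)-eigenspace of \(V_pA_{\chi_0}\otimes\Qbar_p\). The action of \(G_{\Q_p}\) on the coefficients commutes with \(M\) and permutes the eigenspaces of the deck group transitively. So the image of \(M\) in \(\GL(V_pA_{\chi_0})\) is virtually solvable. This contradicts Proposition \ref{prop:new}.
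\end{proof}

We can now reconstruct the curve.

\begin{thm}\label{thm:main}
Let \(k/K\) be a Galois extension, and let \(X,Y\) be hyperbolic curves over \(k\) with \(\rho_X(G_k)\) infinite. Then \eqref{GC} is bijective, and \(f\mapsto f^*\) is an equivalence \(\Isom_k(X,Y)\to\ISOM_k(\Fet{Y},\Fet{X})\).
\end{thm}

\begin{proof}
Replacing \(K\) by a finite extension inside \(k\), we may assume that \(X\) and \(Y\) are defined over \(K\). By (M), an isomorphism \(X_{\Kbar}\to Y_{\Kbar}\) is determined by the outer isomorphism \(\Pi_X\to\Pi_Y\) that it induces. In particular, \eqref{GC} is injective.

Let \(\alpha:\Delta_X\to\Delta_Y\) be a \(G_k\)-equivariant outer isomorphism. The set of all such is a torsor under the centralizer \(Z\) of \(\rho_X(G_k)\), so it is finite by Theorem \ref{thm:cent}. Since \(G_k\) is normal, \(G_K\) acts continuously on this set by conjugation. Hence \(\alpha\) is equivariant for an open subgroup of \(G_K\). By (M), some isomorphism \(f:X_{\Kbar}\to Y_{\Kbar}\) induces the same outer isomorphism \(\Pi_X\to\Pi_Y\) as \(\alpha\). Every \(G_k\)-conjugate of \(f\) has the same property, so \(f\) is defined over \(k\).

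Now \(f_*^{-1}\alpha\) lies in \(Z\), so it is geometric by Theorem \ref{thm:cent}. It is trivial in \(\Out(\Pi_X)\), and therefore trivial. Thus \eqref{GC} is surjective.

By the theory of Galois categories, the target of \eqref{GC} is the set of isomorphism classes of \(\ISOM_k(\Fet{Y},\Fet{X})\). The automorphism group of each object is the centralizer of \(\pi_1(Y)\) in \(\Delta_Y\), which is trivial. This gives the last assertion.
\end{proof}

\begin{rem}\label{rem:sharp}
If \(\rho_X(G_k)\) is finite, then \(\rho_X\) becomes trivial over a finite extension of \(k\). Over that extension, the target of \eqref{GC} for \(Y=X\) is the infinite group \(\Out(\Delta_X)\), whereas the source is finite.
\end{rem}

\begin{cor}\label{cor:fields}
Let \(k/K\) be a Galois extension with \(\Qbar\not\subset k\), and let \(k_0\) be a subfield of a finitely generated extension \(k'\) of \(k\). Then \eqref{GC} is bijective for all hyperbolic curves over \(k_0\).
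\end{cor}

\begin{proof}
Write \(k'=k(x_1,\dots,x_n)\). This field is Galois over the finitely generated field \(K(x_1,\dots,x_n)\). By (FJ), the extension \(k\Qbar/k\) is infinite, so \(\Qbar\not\subset k'\). By Lemma \ref{lem:infinite} and Theorem \ref{thm:main}, \eqref{GC} is bijective over \(k'\).

Let \(X,Y\) be hyperbolic curves over \(k_0\), and choose \(\overline{k_0}\subset\overline{k'}\). Geometric fundamental groups are unchanged by this extension. A \(G_{k_0}\)-equivariant outer isomorphism \(\Delta_X\to\Delta_Y\) is \(G_{k'}\)-equivariant, so it comes from a unique isomorphism \(f\) over \(\overline{k'}\). The scheme of isomorphisms between two hyperbolic curves is finite, so \(f\) is defined over \(\overline{k_0}\). By uniqueness, \(f\) is fixed by \(G_{k_0}\), and hence it is defined over \(k_0\).
\end{proof}

\end{document}
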